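\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{question*}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\title{Invariant continua through Cremer and Siegel points,\\ and periodic boundary points of Fatou components}
\author{Claude}
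\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a holomorphic map with an irrationally indifferent fixed point. We prove that the Siegel compacta (hedgehogs) around this point accumulate at a critical point, unless they leave every compact subset of the domain of $f$. Nothing is assumed about the rotation number, the degree or the singular values, and the first alternative holds for every rational map of degree at least two. We deduce that $f$ is univalent near every invariant continuum which contains the fixed point and no critical point. Consequently, if the boundaries of a cycle of Fatou components avoid the critical points and the essential singularities, then they contain no Cremer point, and no periodic point at all in the case of Siegel disks. The main tool is an inequality for harmonic measure under inverse branches, whose total error is bounded by an area.
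\end{abstract}

\section{Introduction}

Let $f$ be a rational map of degree at least two, or a transcendental meromorphic function. Repelling periodic points are dense in its Julia set, but it is much harder to decide which periodic points lie on the boundary of a given periodic Fatou component $U$. Przytycki and Zdunik \cite{PZ} showed that they are dense in $\partial U$ when $U$ is an attracting or parabolic basin of a rational map. Jov\'e \cite{Jove,JovePesin} obtained transcendental versions, under conditions on the \emph{postsingular set} $P(f)$, the closure of the forward orbits of the singular values.

The arguments of \cite{Jove} pull back disks which avoid $P(f)$. They cannot be used at a Cremer point or on the boundary of a Siegel disk, since both are contained in $P(f)$. It is therefore natural to ask whether the boundary of a Siegel disk can contain a periodic point, and when the boundary of a Fatou component can contain a Cremer point. Both problems depend on the same issue: how far the dynamics around an irrationally indifferent fixed point remains injective. This is the subject of the present paper.

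We work in a general setting. Let $\Omega\subset\Ch$ be a domain and let $f\colon\Omega\to\Ch$ be holomorphic. If $\Omega=\Ch$, we assume that $f$ has degree at least two. Let $z_0$ be a fixed point with multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational. It is a \emph{Siegel point} if $f$ is linearizable at $z_0$, and a \emph{Cremer point} otherwise.

At an attracting fixed point of a rational map, the linearization extends until it meets a critical point. This is no longer true at $z_0$, where the linearization may stop earlier or may not exist. P\'erez-Marco \cite{PM} found the appropriate substitute for linearization domains.

\begin{defi*}{\bf (Siegel compacta and mother hedgehog)}
A \emph{Siegel compactum} is a continuum $K\subset\Omega$, with $z_0\in K$ and $K\neq\{z_0\}$, such that $\Ch\smallsetminus K$ is connected, $f(K)=K$, and $f$ is univalent in a neighbourhood of $K$. The \emph{mother hedgehog} $M$ is the closure in $\Ch$ of the union of all Siegel compacta.
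\end{defi*}

Siegel compacta always exist, and each of them can be enlarged (Thm.~\ref{thm-PM}). The process of enlarging them could come to an end at a critical point, or at the boundary of $\Omega$. But it could also end because two distant parts of the compacta acquire, in the limit, the same image. The following question, which gives its title to \cite{Childers}, asks whether this can be the only obstruction.

\begin{question*}
Does the mother hedgehog contain a critical point?
\end{question*}

We answer it for all holomorphic maps.

\begin{thmA}{\bf (Siegel compacta reach critical points)}
The mother hedgehog contains a critical point of $f$ or a point of $\partial\Omega$. In particular, if $f$ is a rational map, then it contains a critical point.
\end{thmA}

The second alternative cannot be omitted, as shown by $e^{2\pi i\theta}(e^z-1)$. Theorem A imposes a strong restriction on every invariant continuum through $z_0$.

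\begin{thmB}{\bf (Local univalence implies univalence)}
Let $\Lambda\subset\Omega$ be a continuum with $z_0\in\Lambda$ and $f(\Lambda)\subset\Lambda$. If $\Lambda$ contains no critical point, then it is contained in a Siegel compactum. In particular, $f$ is univalent in a neighbourhood of $\Lambda$, and $z_0$ is the only periodic point in $\Lambda$.
\end{thmB}

We now return to periodic boundary points. As in \cite{Jove}, we use the class $\mathbb K$ of maps which are meromorphic outside a compact countable set of essential singularities \cite{BDH}. It is closed under composition and includes the transcendental meromorphic functions; we also allow rational maps of degree at least two. Let $\mathcal H$ be the set of irrationals $\theta$ such that every analytic circle diffeomorphism with rotation number $\theta$ is analytically conjugate to a rotation. It contains all Diophantine numbers \cite{Yoccoz}.

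\begin{corC}{\bf (Periodic boundary points)}
Let $f\in\mathbb K$ and let $U$ be a periodic Fatou component, of any connectivity. Assume that the boundaries in $\Ch$ of the components in the cycle of $U$ contain no critical point and no essential singularity of $f$. Then the following hold.
\begin{enumerate}[label={\em(\alph*)}]
\item Every periodic point in $\partial U$ is repelling or parabolic.
\item If $U$ is a Siegel disk, then the return map is univalent in a neighbourhood of $\overline U$, there is no periodic point in $\partial U$, and the rotation number is not in $\mathcal H$.
\end{enumerate}
\end{corC}

The hypothesis concerns only the critical points, and not their orbits, which may well accumulate on $\partial U$. Our last result says that asymptotic values with bounded orbits are not enough to produce a Cremer point or a Siegel disk.

\begin{corD}{\bf (Bounded postsingular sets)}
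Let $f$ be a transcendental entire function with an irrationally indifferent cycle. Then $P(f)$ is unbounded or contains a critical point. In particular, $P(f)$ is unbounded whenever $f$ has no critical points.
\end{corD}

Let us compare these statements with earlier work. Childers \cite{Childers} answered the Question for quadratic polynomials. For these maps, Dudko and Lyubich \cite{DL} obtained the stronger conclusion that the fixed point and the critical point lie in an invariant continuum on which the map is injective. Their pseudo-Siegel bounds were recently extended to a multicritical class of polynomials by Dudko, Luo and Zhang \cite{DLZ}. Theorem A needs no global structure, and applies equally to rational, transcendental and locally defined maps.

Theorem B was also unknown when $\Lambda$ is the closure of a Siegel disk. Following Ghys \cite{Ghys}, Herman \cite{Herman} proved that $f$ cannot be univalent near the boundary of a relatively compact Siegel disk if $\theta\in\mathcal H$. The conjecture that the boundary then contains a critical point (see \cite{CR}) is the last assertion of Corollary C(b). It was known for polynomials with at most two critical values \cite{Herman,CR}, for some entire functions \cite{BF}, and for rotation numbers of bounded type \cite{GS}. Periodic points had been excluded from the boundary of a Siegel disk for polynomials which are injective on it \cite{Rogers}, and for entire functions when infinity is accessible from the disk \cite{JF}.

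We now describe the proof of Theorem A. The complement of a Siegel compactum $K$ is a topological disk, and $f^{-1}$ induces an analytic diffeomorphism of its ideal boundary. The difficulty is that this circle map could degenerate as $K$ grows, because the complement may develop long and narrow channels. To rule this out, we fix a small combinatorial scale, and assume that the arcs of this scale have harmonic measure at most $\beta$ when seen from points far from $K$. We then show that the same is true with $\beta/2$. Hence the assumption survives as $K$ grows, and it prevents any degeneration.

This improvement has three ingredients. First, inverse branches decrease the harmonic measure of an arc only by an error, and the sum of the errors along an orbit is controlled by an area. Second, this inequality gives real bounds, by pulling back a shortest arc as in the theory of critical circle maps \cite{Swiatek}. Third, the real bounds give return maps of bounded distortion outside $K$, similar to those on P\'erez-Marco's quasi-invariant curves \cite{PMDulac}, and these cannot act on disks of definite size. Area estimates of a different kind have recently been used to exclude wandering domains \cite{DPU,Ye}.

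\begin{remark*}{\bf (What is not proved)}
We do not show that $f$ is injective on $M$, nor that the critical point in Theorem A is recurrent. Siegel disks with a critical point on the boundary, and Herman rings, are not covered by Corollary C(b).
\end{remark*}

\vspace{0.2cm}
{\bf Structure of the paper.} Section \ref{sect-prelim} contains the necessary facts on hyperbolic geometry, harmonic measure and Siegel compacta. The estimates on inverse branches, which are the core of the paper, are in Section \ref{sect-branches}. Theorems A and B are proved in Section \ref{sect-AB}, and Corollaries C and D in Section \ref{sect-CD}.

\vspace{0.2cm}
{\bf Notation.} We write $D(z,r)$ for Euclidean disks, $dA$ for Euclidean area, and $a\asymp b$ if $a/b$ lies between two positive absolute constants. The set of non-critical points of $f$ in $\Omega$ is denoted by $V$. Since $V\neq\Ch$, we may and do assume that $V\subset\C$. Siegel compacta are contained in $V$, and branches of $f^{-1}$ are understood to take values in $V$.

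\section{Preliminaries}\label{sect-prelim}

Throughout this section, $K\subset\C$ is a continuum with more than one point, such that $X\coloneqq\Ch\smallsetminus K$ is connected. We let $d(w)$ be the Euclidean distance from $w$ to $K$, with $d(\infty)=\infty$.

\subsection{Hyperbolic geometry outside a continuum}

We denote by $\rho_X$, $\dist_X$ and $D_X(w,R)$ the hyperbolic density (of curvature $-1$), distance and disks of $X$.

\begin{lemma}{\bf (Koebe and Gehring--Hayman estimates)}\label{lemma-GH}
There is an absolute constant $C_0\geq2$ such that the following hold for $w\in X\cap\C$.
\begin{enumerate}[label={\em(\alph*)}]
\item If $d(w)\leq\diam K$, then $\frac1{6d(w)}\leq\rho_X(w)\leq\frac2{d(w)}$.
\item If $r\leq\diam K/C_0$ and $\zeta$ is joined to $w$ by a curve in $X\cap D(w,r)$, then the hyperbolic geodesic from $w$ to $\zeta$ lies in $D(w,C_0r)$.
\end{enumerate}
\end{lemma}
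\begin{proof}
The upper bound in (a) is the Schwarz lemma. In a simply connected plane domain, the density is at least half the reciprocal of the distance to the boundary, and the diameter of a geodesic segment is at most an absolute constant times that of any curve in the domain with the same endpoints \cite[Cor.~1.4, Thm.~4.20]{Pom}. Apply these facts to the image of $X$ under $z\mapsto1/(z-a)$. For (a), take $a\in K$ at distance at least $\frac12\diam K$ from a point of $K$ nearest to $w$. For (b), take $a\in K$ at distance at least $\frac12\diam K$ from $w$.
\end{proof}

It follows from (a) that
\begin{equation}\label{eq-lip}
\log\min\{d(\cdot),\diam K\}\ \text{ is $6$-Lipschitz with respect to }\dist_X.
\end{equation}
In particular, if $d(w)\leq e^{-12}\diam K$, then $D_X(w,2)$ has Euclidean diameter comparable to $d(w)$, and $\rho_X\asymp1/d(w)$ on it.

\subsection{Harmonic measure and lenses}

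By means of a Riemann map $\psi\colon\D\to X$, we identify the ideal boundary of $X$ with $\partial\D$. An \emph{arc} is always a closed arc of this circle, and $\omega(w,T)$ is the harmonic measure of the arc $T$ at $w\in X$. The Green function of $X$ is denoted by $g_X$, normalized so that $g_\D(0,x)=-\log|x|$.

\begin{defi}{\bf (Lens)}
Given an arc $T$ and $\alpha\in(0,1)$, the \emph{lens} of level $\alpha$ over $T$ is
\[P_\alpha(T)\coloneqq\{w\in X\colon\omega(w,T)>\alpha\}.\]
\end{defi}

Let $t$ be the signed distance from $w$ to the geodesic joining the endpoints of $T$, positive on the side of $T$. Then $\omega(w,T)=\frac2\pi\arctan e^t$. Hence lenses are bounded by curves equidistant from this geodesic, $P_{1/2}(T)$ is a hyperbolic half-plane, and $P_\alpha(T)$ is hyperbolically convex for $\alpha\leq1/2$. Moreover, there is an absolute constant $C_1\geq1$ with the following property. If $\alpha'>\alpha$ are the levels of two such curves at distance $1$ from each other, then
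\begin{equation}\label{eq-levels}
\frac{\alpha'-\alpha}{1-\alpha}\geq\frac{\alpha}{C_1}.
\end{equation}
Indeed, the left-hand side is continuous and positive, it is asymptotic to $(e-1)\alpha$ as $\alpha\to0$, and it tends to $1-1/e$ as $\alpha\to1$.

\begin{lemma}{\bf (Green function and harmonic measure)}\label{lemma-green}
Assume that $\omega(w,T)\geq\frac1{400}$ and $d(w)\leq e^{-12}\diam K$. Let $N$ be a bounded open set containing $D_X(w,1)$. Then, for an absolute constant $C_2$,
\[\int_{X\cap N}g_X(w,\eta)\,dA(\eta)\leq C_2\int_{X\cap N}\omega(\eta,T)\,dA(\eta).\]
\end{lemma}
\begin{proof}
Let $D\coloneqq D_X(w,1)$. By Harnack's inequality, $\omega(\cdot,T)\geq\frac1{400e}$ on $\overline D$. Since $g_X(w,\cdot)<1$ on $\partial D$, the maximum principle gives $g_X(w,\cdot)\leq400e\,\omega(\cdot,T)$ outside $D$. On $D$ the density $\rho_X$ is constant up to an absolute factor. Hence $\int_Dg_X(w,\cdot)\,dA\asymp\Area(D)\leq400e\int_D\omega(\cdot,T)\,dA$.
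\end{proof}

\subsection{Siegel compacta and their external maps}\label{subsect-compacta}

If $K$ is a Siegel compactum, we denote by $G$ the inverse of $f$ in a neighbourhood of $K$, so that $G(K)=K$. Since $f(K)=K$, every branch of $f^{-1}$ sends points of $X$ to points of $X$.

\begin{thm}{\bf (P\'erez-Marco, {\normalfont\cite[Thms.~1 and 2]{PM}})}\label{thm-PM}
\begin{enumerate}[label={\em(\alph*)}]
\item Let $O$ be a Jordan domain with smooth boundary and $z_0\in O$. Assume that $f$ and the branch of $f^{-1}$ fixing $z_0$ are defined and univalent near $\overline O$. Then there is a Siegel compactum contained in $\overline O$ which meets $\partial O$.
\item For every Siegel compactum, the map $h\coloneqq\psi^{-1}\circ G\circ\psi$ extends to an analytic diffeomorphism of $\partial\D$, with rotation number $\pm\theta$.
\end{enumerate}
\end{thm}

We call $h$ the \emph{external map}. By Denjoy's theorem it is topologically conjugate to a rotation. The \emph{dynamical length} $\|I\|$ of an arc $I$ is its measure for the invariant probability of $h$.

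Let $q_n$ be the denominators of the convergents of $\theta$, and let $\ell_n$ be the distance from $q_n\theta$ to $\mathbb Z$. We only consider $n$ with $6\ell_n<1$. The map $h^{q_n}$ moves every point by dynamical length $\ell_n$, always in the same direction. If $\|J\|=\ell_n$, then any $q_{n+1}$ consecutive iterates of $J$ have disjoint interiors, and any $q_n+q_{n+1}$ consecutive iterates cover the circle. In particular,
\begin{equation}\label{eq-overlap}
\sum_{k=0}^{6q_{n+1}}\omega(\cdot,h^k(T))\leq42\qquad\text{whenever }\|T\|\leq6\ell_n.
\end{equation}

The next two lemmas are standard. In both of them $\psi(0)=\infty$, and we write
\[O(s)\coloneqq\Ch\smallsetminus\psi(\{|x|\leq s\}),\qquad 0<s<1.\]
These Jordan domains shrink to $K$ as $s\to1$.

\begin{lemma}{\bf (No other periodic points)}\label{lemma-periodic}
The only periodic point in a Siegel compactum is $z_0$.
\end{lemma}
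\begin{proof}
Fix $k\geq1$, and take $s$ close to $1$. Then $f^k$ is holomorphic near $\overline{O(s)}$. As $h^{-k}$ has no fixed points on $\partial\D$, for $|x|=s$ the points $x$ and $h^{-k}(x)$ have different arguments. Thus the loop of pairs $(x,h^{-k}(x))$ can be deformed to $(x,e^{i\varepsilon}x)$, through pairs of distinct points of $\D\smallsetminus\{0\}$. Applying $\psi$, we see that $f^k(z)-z$ has the same winding number along $\partial O(s)$ as the tangent vector, namely $1$. Hence $f^k$ has exactly one fixed point in $O(s)$.
\end{proof}

\begin{lemma}{\bf (Continuity of external maps)}\label{lemma-cont}
Let $K_j$ and $K$ be Siegel compacta whose Riemann maps satisfy $\psi_j\to\psi$ locally uniformly. Let $Z\subset X$ be compact, and fix $n$. Then the maximum of $\omega(w,T)$ over $w\in Z$ and $\|T\|=6\ell_n$, computed for $K_j$, converges to the one computed for $K$.
\end{lemma}
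\begin{proof}
Take $s$ such that $G$ is defined near $\overline{O(s)}$. For large $j$, it is also defined near the corresponding closed domain for $K_j$, and it is the inverse of $f$ near $K_j$. Hence the external map $h_j$ is defined and has no zeros on $\{s\leq|x|<1\}$, and $h_j\to h$ uniformly on $\{|x|=s\}$. By reflection and the maximum principle, $h_j\to h$ uniformly on $\partial\D$. The arcs of dynamical length $6\ell_n$ are those from $x$ to $h^{6q_n}(x)$, so they converge uniformly. Finally, $\psi_j^{-1}\to\psi^{-1}$ uniformly on $Z$.
\end{proof}

\section{Inverse branches outside a Siegel compactum}\label{sect-branches}

We fix a Siegel compactum $K_0$ and a compact set $L$ with $K_0\subset L\subset V$ and $f(L)\subset L$. In this section, $K$ is any Siegel compactum with $K_0\subset K\subset L$. It is essential that no constant depends on $K$.

Since $f$ is locally injective near $L$, there is $\rho\in(0,\diam K_0)$ with the following property. Each point $a$ in the $\rho$-neighbourhood $N$ of $L$ belongs to $V$, has a finite image, and there is a branch of $f^{-1}$ on $D(f(a),\rho)$ sending $f(a)$ to $a$. Put $r\coloneqq\rho/C_0$. By \eqref{eq-lip}, every sufficiently small $\delta>0$ satisfies $\delta\leq e^{-12}\diam K_0$ and
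\begin{equation}\label{eq-delta}
D_X(w,2)\subset D(w,r)\subset N\qquad\text{whenever }w\in X\text{ and }d(w)\leq\delta.
\end{equation}
We fix such a $\delta$, and define
\[Z(K)\coloneqq\{w\in\Ch\colon d(w)\geq\delta\},\qquad m_n(K)\coloneqq\max\{\omega(w,T)\colon w\in Z(K),\ \|T\|=6\ell_n\}.\]
For a fixed $K$ we have $m_n(K)\to0$, because $Z(K)$ is a compact subset of $X$. The goal of this section is the following statement.

\begin{prop}{\bf (Self-improvement)}\label{prop-gap}
There exist $\beta>0$ and $n_0$, independent of $K$, such that for all $n\geq n_0$,
\[m_n(K)\leq\beta\quad\Longrightarrow\quad m_n(K)\leq\beta/2.\]
\end{prop}

From now on we assume that $m_n(K)\leq\beta$, where $\beta$ is small and will be fixed in Proposition \ref{prop-iterated}. This assumption is used in the form
\begin{equation}\label{eq-near}
\|T\|\leq6\ell_n\ \text{ and }\ \omega(w,T)>\beta\quad\Longrightarrow\quad d(w)<\delta.
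\end{equation}
We put $\alpha_0\coloneqq C_1\beta$, and require that $\alpha_0+\beta<\frac1{400}$.

\subsection{Harmonic measure under inverse branches}

For $\alpha$ close to $1$, the lens $P_\alpha(T)$ lies in the domain of $G$. We first continue $G$ to a much larger lens. The continuation depends on $T$, but we keep the same letter for it.

\begin{lemma}{\bf (Continuation to lenses)}\label{lemma-continuation}
If $\|T\|\leq6\ell_n$, then $G$ continues to a branch of $f^{-1}$ on $P_{\alpha_0}(T)$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the infimum of the levels of the lenses to which $G$ continues, and suppose that $\alpha>\alpha_0$. Then $G$ continues to $P\coloneqq P_\alpha(T)$. The function $\omega(G(\cdot),h(T))$ is positive and harmonic on $P$, and it tends to $1$ at interior points of $T$. By the maximum principle,
\[\omega(G(w),h(T))\geq\frac{\omega(w,T)-\alpha}{1-\alpha},\qquad w\in P.\]
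Let $\Sigma\subset P$ be the curve at hyperbolic distance $1$ from $\partial P\cap X$, and let $w\in\Sigma$. By \eqref{eq-levels}, both $\omega(w,T)$ and $\omega(G(w),h(T))$ exceed $\beta$. By \eqref{eq-near}, both $w$ and $G(w)$ lie within $\delta$ of $K$. Therefore the germ of $G$ at $w$ extends to a branch $F_w$ of $f^{-1}$ on $D(w,\rho)$, and this disk contains $D_X(w,2)$.

A point $\zeta$ at distance less than $2$ from $\Sigma$ has a unique nearest point $w(\zeta)\in\Sigma$, which depends continuously on $\zeta$. If $w'\in\Sigma$ is close to $w$, then $F_w$ and $F_{w'}$ agree near $w$, and hence wherever both are defined. Thus $\zeta\mapsto F_{w(\zeta)}(\zeta)$ is holomorphic. It agrees with $G$ at points of $P$, by continuation along the geodesics orthogonal to $\Sigma$. So $G$ continues to a lens of level less than $\alpha$, a contradiction.
\end{proof}

If $G$ were defined on all of $X$, it could only increase harmonic measure. The next lemma bounds the error. In probabilistic terms, a Brownian path from $w$ contributes to the error only if it both leaves the lens and travels a Euclidean distance $r$.

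\begin{lemma}{\bf (Harmonic measure inequality)}\label{lemma-step}
Let $\|T\|\leq6\ell_n$ and $\omega(w,T)\geq\frac1{400}$. Then, for every arc $I\subset T$,
\[\omega(G(w),h(I))\geq\omega(w,I)-\frac{2\alpha_0}{\pi r^2}\int_{X\cap N}g_X(w,\eta)\,dA(\eta).\]
\end{lemma}
\begin{proof}
Let $P\coloneqq P_{\alpha_0}(T)$. The functions $\omega(\cdot,I)$ and $\omega(G(\cdot),h(I))$ have the same boundary values on $T$, except at finitely many points, and $\omega(\cdot,I)\leq\alpha_0$ on $\partial P\cap X$. Hence
\begin{equation}\label{eq-crude}
\omega(\zeta,I)-\omega(G(\zeta),h(I))\leq\alpha_0,\qquad\zeta\in P.
\end{equation}
Taking $I=T$ and using \eqref{eq-near}, we see that $w$ and $G(w)$ lie within $\delta$ of $K$. So the germ of $G$ at $w$ extends to a branch $F$ of $f^{-1}$ on $D(w,\rho)$.

Let $W$ be the component of $X\cap D(w,r)$ containing $w$. We claim that $F=G$ on $W\cap P$. Indeed, let $\zeta\in W\cap P$. The geodesic from $w$ to $\zeta$ lies in $P$, by convexity, and in $D(w,\rho)$, by Lemma \ref{lemma-GH}(b). The two branches therefore agree along it.

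Consider the bounded harmonic function
\[u(\zeta)\coloneqq\omega(\zeta,I)-\omega(F(\zeta),h(I)),\qquad\zeta\in W.\]
We have $u\leq\alpha_0$ on all of $W$. On $W\cap P$ this is \eqref{eq-crude}, and outside $P$ it holds because $\omega(\cdot,I)\leq\alpha_0$. Now let $\zeta\in W$ tend to a point $x$ of the ideal boundary of $X$, which is not an endpoint of $I$. If $x\notin I$, then $\omega(\zeta,I)\to0$. If $x\in I$, then eventually $\zeta\in P$, so $F(\zeta)=G(\zeta)$ and $\omega(F(\zeta),h(I))\to1$. In both cases $\limsup u(\zeta)\leq0$.

We compare $u$ with
\[H(\zeta)\coloneqq|\zeta-w|^2+\frac2\pi\int_{X\cap N}g_X(\zeta,\eta)\,dA(\eta).\]
This function is non-negative. It is harmonic on $W$, since $W\subset X\cap N$ and the two terms have Laplacians $4$ and $-4$ there. It is at least $r^2$ on $\partial W\cap X\subset\partial D(w,r)$. The maximum principle on $\psi^{-1}(W)$, with two exceptional boundary points, gives $u\leq\alpha_0H/r^2$. Evaluating at $w$ proves the lemma.
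\end{proof}

The point of this form of the error is that it can be summed along an orbit.

\begin{prop}{\bf (Iterated inverse branches)}\label{prop-iterated}
If $\beta$ is small enough, depending only on $r$ and $\Area(N)$, then the following holds. Let $\|T\|\leq6\ell_n$ and $0\leq k\leq6q_{n+1}$. Then $G^k$ continues to a branch of $f^{-k}$ on $P_{1/200}(T)$, and
\[\omega(G^k(w),h^k(I))\geq\omega(w,I)-\tfrac1{400}\]
for all $w\in P_{1/200}(T)$ and all arcs $I\subset T$. In particular, $G^k(w)$ lies within $\delta$ of $K$.
\end{prop}
\begin{proof}
We use induction on $k$, the case $k=0$ being clear. Assume the statement for all $j<k$, and put $w_j\coloneqq G^j(w)$. Then $\omega(w_j,h^j(T))\geq\frac1{400}$ for $j<k$. Hence $w_k$ is defined by the continuation of $G$ to the lens over $h^{k-1}(T)$, and Lemma \ref{lemma-step} applies at each step. By Lemma \ref{lemma-green} and \eqref{eq-overlap}, the sum of the errors is at most
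\[\frac{2\alpha_0C_2}{\pi r^2}\int_{X\cap N}\sum_{j<k}\omega(\eta,h^j(T))\,dA(\eta)\leq\frac{84\,C_1C_2\Area(N)}{\pi r^2}\,\beta.\]
We fix $\beta$ so that this is at most $\frac1{400}$. The last assertion follows from \eqref{eq-near}.
\end{proof}

\subsection{Real bounds}

Choose any base point $o\in Z(K)$, and normalize the Riemann map by $\psi(0)=o$. We write $|I|\coloneqq\omega(o,I)$, which is the normalized length of $I\subset\partial\D$. Note that $|T|\leq\beta$ whenever $\|T\|\leq6\ell_n$.

\begin{lemma}{\bf (Neighbouring arcs are comparable)}\label{lemma-real}
If two arcs $I$ and $I'$ of dynamical length $2\ell_n$ intersect, then $|I|\asymp|I'|$.
\end{lemma}
\begin{proof}
Among the arcs of dynamical length $\ell_n$, let $J$ be one with $|J|$ minimal. Put $J_k\coloneqq h^k(J)$ and $q\coloneqq q_n$. The arcs $J_{-q}$ and $J_q$ are adjacent to $J$, on opposite sides, and are at least as long as $J$. Let $\xi$ be the midpoint of $J$ and $w\coloneqq\psi((1-|J|)\xi)$. Bounding the Poisson kernel from below, we find that each of the three arcs has harmonic measure at least $(1+3\pi)^{-2}>\frac1{109}$ at $w$.

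Let $0\leq k\leq6q_{n+1}$, and apply Proposition \ref{prop-iterated} to the union of the three arcs. Each of $J_{k-q}$, $J_k$ and $J_{k+q}$ then has harmonic measure at least $\frac1{200}$ at the point $a\coloneqq\psi^{-1}(G^k(w))$. An arc with this property has length at least $c(1-|a|)$, and it comes within $C(1-|a|)$ of $a$, for absolute constants $c$ and $C$. Thus the distance between $J_{k-q}$ and $J_{k+q}$ is at most an absolute constant times the length of either. This distance is comparable to $|J_k|$, since the three arcs have total length at most $\beta$. So $|J_k|\leq C'|J_{k\pm q}|$ with $C'$ absolute, and consequently
\[|J_k|\asymp|J_{k+q}|\qquad\text{for }0\leq k\leq6q_{n+1}-q.\]
Finally, a point of $I\cap I'$ belongs to some $J_k$ with $2q\leq k<3q+q_{n+1}$. The five consecutive arcs $J_{k+iq}$, $|i|\leq2$, have comparable lengths and cover $I\cup I'$. Each of $I$ and $I'$ contains one of them.
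\end{proof}

For an arc $I$ with $\|I\|=2\ell_n$, let $3I$ be the union of $I$ and the two adjacent arcs of the same dynamical length. Let $\xi_I$ be the midpoint of $I$ in $\partial\D$.

\begin{lemma}{\bf (Return maps have bounded distortion)}\label{lemma-return}
There are absolute constants $\kappa>0$ and $C_3$ such that the following hold for every arc $I$ with $\|I\|=2\ell_n$. We write $P\coloneqq P_{1/2}(3I)$ and $w_I\coloneqq\psi((1-\kappa|I|)\xi_I)$.
\begin{enumerate}[label={\em(\alph*)}]
\item There is a round disk $D_I$ with $D_I\cap\D=\psi^{-1}(P)$, to which $h^k$ extends univalently for $0\leq k\leq6q_{n+1}$. It contains all points within $2\kappa|I|$ of $I$.
\item The point $w'_I\coloneqq G^{q_n}(w_I)$ satisfies $\dist_X(w_I,w_I')\leq C_3$.
\item The set $G^{q_n}(P)$ contains $D_X(w_I',1/C_3)$. On this disk, the derivative of $f^{q_n}$ with respect to the hyperbolic metric lies between $1/C_3$ and $C_3$.
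\end{enumerate}
\end{lemma}
\begin{proof}
Let $D_I$ be the disk bounded by the circle orthogonal to $\partial\D$ at the endpoints of $3I$. By Proposition \ref{prop-iterated}, $h^k$ continues to $D_I\cap\D$. It is injective there, because $G^k$ is a branch of $f^{-k}$. It omits $0$, because $G^k(P)$ does not meet $Z(K)$. Hence it extends by reflection to a univalent holomorphic map on $D_I$.

By Lemma \ref{lemma-real}, both components of $3I\smallsetminus I$ have length comparable to $|I|$. So, for a small absolute $\kappa$, the set $S$ of points within $2\kappa|I|$ of $I$ lies in $D_I$, and has bounded diameter in the hyperbolic metric of $D_I$. This proves (a).

The arc $h^{q_n}(I)$ meets $I$, so $|h^{q_n}(I)|\asymp|I|$. By Koebe's distortion theorem, $|(h^{q_n})'|\asymp1$ on $S$. Let $a\coloneqq\psi^{-1}(w_I)$. Then the distance from $h^{q_n}(a)$ to $I$ is at most an absolute constant times $|I|$. Moreover, the image of $D(a,\kappa|I|/2)$ lies in $\D$, and contains a disk centred at $h^{q_n}(a)$ with radius comparable to $|I|$. Statements (b) and (c) follow.
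\end{proof}

\subsection{Proof of Proposition \ref{prop-gap}}

We first show that the points $w_I$ are much closer to $K$ than we have assumed.

\begin{lemma}{\bf (Return maps act on small disks)}\label{lemma-small}
For every $\varepsilon>0$ there is $n_0$ with the following property. If $n\geq n_0$ and $m_n(K)\leq\beta$, then $d(w_I)<\varepsilon$, for every base point $o\in Z(K)$ and every arc $I$ with $\|I\|=2\ell_n$.
\end{lemma}
\begin{proof}
Otherwise, for infinitely many $n$ there are a compactum, a base point and an arc, all depending on $n$, such that $d(w_I)\geq\varepsilon$. Both $w_I$ and $w'_I$ lie within $\delta$ of $K$. By Lemmas \ref{lemma-return} and \ref{lemma-GH}(a), together with \eqref{eq-lip}, there is an absolute constant $c>0$ such that
\[D(w'_I,c\varepsilon)\subset G^{q_n}(P_{1/2}(3I))\qquad\text{and}\qquad|(f^{q_n})'|\geq c\ \text{ on }D(w'_I,c\varepsilon).\]
The centres $w_I'$ lie in the bounded set $N$. Passing to a subsequence, all these disks contain a fixed disk $B$.

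For $0\leq j\leq q_n$, the iterate $f^j$ is defined and univalent on $B$, and $f^j(B)\subset G^{q_n-j}(P_{1/2}(3I))$. By Proposition \ref{prop-iterated}, the latter set is contained in $N$, and $\omega(\cdot,h^{q_n-j}(3I))\geq\frac14$ on it. Hence \eqref{eq-overlap} gives
\[\sum_{j=0}^{q_n}\Area(f^j(B))\leq168\Area(N).\]
The sets $f^j(B)$ do not depend on $n$. Letting $n\to\infty$, we conclude that $\Area(f^j(B))\to0$ as $j\to\infty$. This contradicts the inequality $\Area(f^{q_n}(B))\geq c^2\Area(B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gap}]
Suppose that $\beta/2<m_n(K)\leq\beta$. Then there are $o\in Z(K)$ and an arc $I$ with $\|I\|=2\ell_n$ such that $\omega(o,3I)>\beta/2$. We take $o$ as the base point. By Lemma \ref{lemma-real}, $|I|\asymp\beta$. Hence $\dist_X(o,w_I)\leq R$, where $R$ depends only on $\beta$. Since $d(o)\geq\delta$, it follows from \eqref{eq-lip} that $d(w_I)\geq\delta e^{-6R}$. By Lemma \ref{lemma-small}, this is impossible for large $n$.
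\end{proof}

\section{Growth of Siegel compacta. Proofs of Theorems A and B}\label{sect-AB}

\subsection{Invariant continua which leave a Siegel compactum}

Statements of the following kind go back to P\'erez-Marco's quasi-invariant curves \cite{PMDulac}; see also \cite{Childers}. We derive the version we need from Section \ref{sect-branches}.

\begin{prop}{\bf (Invariant continua contain the boundary)}\label{prop-cover}
Let $K$ be a Siegel compactum, and let $\Lambda\subset\Ch$ be a continuum with $f(\Lambda\cap V)\subset\Lambda$. If $\Lambda$ meets $K$ and is not contained in $K$, then $\partial K\subset\Lambda$. In particular, Siegel compacta are totally ordered by inclusion.
\end{prop}
\begin{proof}
Take $o\in\Lambda\smallsetminus K$. We apply Section \ref{sect-branches} with $K_0=L=K$, with $\delta\leq d(o)$, and with base point $o$. For all large $n$ we have $m_n(K)\leq\beta$.

Suppose that a disk $B$ meets $\partial K$ and is disjoint from $\Lambda$. Radial limits of $\psi$ are dense in $\partial K$, so there is $x\in\partial\D$ at which $\psi$ has a radial limit in $B$. Let $I$ be an arc containing $x$, with $\|I\|=2\ell_n$. Consider the geodesics whose endpoints lie on both sides of $I$, at the same distance $t\in(0,\kappa|I|)$ from it. They lie in $P_{1/2}(3I)$, and form a family of curves whose modulus is bounded below. By the length-area principle, one of them, say $\sigma\subset X$, has Euclidean length at most an absolute constant times $\Area(P_{1/2}(3I))^{1/2}$. This tends to $0$ as $n\to\infty$. Since $\sigma$ crosses the image of the radius to $x$ ever closer to its end, we have $\sigma\subset B$ for large $n$.

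Let $Q\subset P_{1/2}(3I)$ be the half-plane bounded by $\sigma$, and let $Q_k\coloneqq G^k(Q)$ for $0\leq k<q_n+q_{n+1}$. By Lemma \ref{lemma-return}(a), the boundary of $Q_k$ in $X$ is $G^k(\sigma)$, and $Q_k$ contains all points of $X$ near the arc $h^k(I)$. These arcs cover the circle, so $X\smallsetminus\bigcup_kQ_k$ is compact. Also, $o\notin Q_k$.

As $\Lambda$ is a continuum which meets $K$, the component of $\Lambda\cap X$ containing $o$ is not relatively compact in $X$. Hence it meets some $Q_k$, and therefore also $G^k(\sigma)$. Applying $f^k$, we get $\Lambda\cap\sigma\neq\emptyset$, a contradiction.

For the last assertion, note that a Siegel compactum which contains $\partial K$ contains $K$, since its complement is connected and contains $\infty$.
\end{proof}

\subsection{Proof of Theorem A}

We have to show that $M$ is not contained in $V$. Suppose that it is. Fix a Siegel compactum $K_0$, and apply Section \ref{sect-branches} with $L\coloneqq M$. Fix $n\geq n_0$ such that $m_n(K_0)\leq\beta$, and let $\mathcal S$ be the set of Siegel compacta $K\supset K_0$ with $m_n(K)\leq\beta$. From now on, $n$ does not change, and Riemann maps send $0$ to $\infty$ with positive residue. The proof has three steps.

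\begin{enumerate}
\item {\em Every element of $\mathcal S$ can be enlarged within $\mathcal S$.}

Let $K\in\mathcal S$. By Proposition \ref{prop-gap}, $m_n(K)\leq\beta/2$. For large $j$, Theorem \ref{thm-PM}(a) applies to the domain $O(1-1/j)$ of Section \ref{subsect-compacta}. It gives a Siegel compactum $K_j$, contained in the closure of this domain and meeting its boundary. By Proposition \ref{prop-cover}, $K\subsetneq K_j$.

By Carath\'eodory's kernel theorem \cite[Thm.~1.8]{Pom}, $\psi_j\to\psi$ locally uniformly. Since $Z(K_j)\subset Z(K)$, Lemma \ref{lemma-cont} gives $\limsup_jm_n(K_j)\leq\beta/2$. Hence $K_j\in\mathcal S$ for large $j$.

\item {\em Inverse branches on a uniform collar.}

Let $K\in\mathcal S$. The circle is covered by a chain of at most $1/\ell_n$ arcs of dynamical length $2\ell_n$, starting from any given one. By Lemma \ref{lemma-real}, there is $c_n>0$, independent of $K$, such that $|I|\geq c_n$ whenever $\|I\|=2\ell_n$. Put $s\coloneqq1-\kappa c_n$.

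By Lemma \ref{lemma-return}(a), $h$ continues along every radius from $\partial\D$ to $\{|x|=s\}$. Nearby radial segments lie in a common lens, so this defines a holomorphic map on $\{s<|x|<1\}$. In other words, $G$ extends to a branch of $f^{-1}$ on the Jordan domain $O(s)\supset K$, and $s$ is the same for all $K\in\mathcal S$.

\item {\em The set $\mathcal S$ has a largest element.}

Since $\mathcal S$ is totally ordered, it contains a non-decreasing sequence $K_j$ whose union is dense in the union of all elements of $\mathcal S$. Let $Y\subset M$ be the closure of this union. Let $X$ be the component of $\Ch\smallsetminus Y$ containing $\infty$, and put $K\coloneqq\Ch\smallsetminus X$. By the kernel theorem, the Riemann maps $\psi_j$ converge locally uniformly to the Riemann map $\psi$ of $X$.

Take $s'\in(s,1)$, and let $O\coloneqq\Ch\smallsetminus\psi(\{|x|\leq s'\})$. This is a Jordan domain containing $K$. For large $j$ it is disjoint from $\psi_j(\{|x|\leq s\})$. By Step 2, the inverse of $f$ near $K_j$ therefore extends to a branch of $f^{-1}$ on $O$. All these branches fix $z_0$, so they are one and the same univalent map $G\colon O\to V$.

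We have $G(K_j)=K_j$ for all large $j$, so $G(Y)=Y$. The set $K$ is the union of $Y$ and its bounded complementary components, and $G$ is a conformal map from a Jordan domain containing $K$ into $\C$. Hence $G(K)=K$. Thus $K\subset V$, $f(K)=K$, and $f$ is univalent on the neighbourhood $G(O)$ of $K$. So $K$ is a Siegel compactum.

Since $Z(K)\subset Z(K_j)$, Lemma \ref{lemma-cont} gives $m_n(K)\leq\beta$. Therefore $K\in\mathcal S$, and $K$ contains every element of $\mathcal S$.
\end{enumerate}
Steps 1 and 3 contradict each other. This proves Theorem A.\qed

\subsection{Proof of Theorem B}

We shall use Theorem A in the following form.

\begin{lemma}{\bf (Boundaries leave compact sets)}\label{lemma-leave}
For every compact set $E\subset V$ there is a Siegel compactum $K$ with $\partial K\not\subset E$.
\end{lemma}
\begin{proof}
Let $\widehat E$ be the union of $E$ and those components of $\Ch\smallsetminus E$ which are contained in $V$. It is a compact subset of $V$. If $\partial K\subset E$, then each component of $\Ch\smallsetminus E$ is either disjoint from $K$ or contained in $K\subset V$. Hence $K\subset\widehat E$. If this held for every Siegel compactum, we would have $M\subset\widehat E\subset V$, contrary to Theorem A.
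\end{proof}

\begin{proof}[Proof of Theorem B]
The continuum $\Lambda$ is a compact subset of $V$. By Lemma \ref{lemma-leave}, there is a Siegel compactum $K$ with $\partial K\not\subset\Lambda$. Both sets contain $z_0$, so Proposition \ref{prop-cover} gives $\Lambda\subset K$. The statement on periodic points follows from Lemma \ref{lemma-periodic}.
\end{proof}

\section{Periodic boundary points. Proofs of Corollaries C and D}\label{sect-CD}

In this section $f\in\mathbb K$, and $\Omega$ is the complement of its set of essential singularities. We use the classification of periodic Fatou components and the density of repelling periodic points in the Julia set \cite{Bergweiler,BDH}.

\begin{lemma}{\bf (Siegel compacta and Fatou components)}\label{lemma-fatou}
If a Siegel compactum $K$ meets a periodic Fatou component $U$, then $z_0\in U$.
\end{lemma}
\begin{proof}
Let $k$ be the period of $U$, and let $z\in K\cap U$. The orbit of $z$ stays in $K$, near which $f^k$ is holomorphic, so $U$ is not a Baker domain. By Lemma \ref{lemma-periodic}, $K$ contains no attracting or parabolic periodic point. Hence $U$ is a rotation domain.

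If $z$ is periodic, then $z=z_0$. Otherwise, the closure of its orbit under $f^k$ is a Jordan curve in $K\cap U$. The bounded domain enclosed by this curve lies in $K$, and is mapped onto itself by $f^k$. Its closure is therefore contained in $U$, and contains a fixed point of $f^k$. By Lemma \ref{lemma-periodic}, this point is $z_0$.
\end{proof}

\begin{proof}[Proof of Corollary C]
The boundary of each component in the cycle is mapped into the boundary of the next one. So no iterate of $f$ has a critical point or an essential singularity on $\partial U$. We may thus replace $f$ by an iterate, and assume that $f(U)\subset U$ and that $\partial U$ is a compact subset of $V$.
\begin{enumerate}[label={(\alph*)}]
\item A periodic point in the Julia set is repelling, parabolic or Cremer. Suppose that $z_0\in\partial U$ is a Cremer point, which we may assume to be fixed. Let $K$ be any Siegel compactum at $z_0$. By Lemma \ref{lemma-fatou}, $K\cap U=\emptyset$. Proposition \ref{prop-cover}, applied to $\Lambda=\overline U$, gives $\partial K\subset\overline U\smallsetminus U=\partial U$. This contradicts Lemma \ref{lemma-leave}.

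\item Let $z_0$ be the centre of $U$. The continuum $\overline U$ is invariant and contains no critical point. By Theorem B, it is contained in a Siegel compactum $K$, and $\partial U$ contains no periodic point.

Suppose that the rotation number is in $\mathcal H$. Then the external map of $K$ is analytically conjugate to a rotation. So it has an invariant Jordan curve in $\D$, close to $\partial\D$. The image of this curve under $\psi$ bounds an invariant Jordan domain containing $K$. Hence $K$ lies in the Fatou set, which is impossible since $\partial U\subset K$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary D]
Suppose that $P\coloneqq P(f)$ is bounded and contains no critical point of $f$. As $P$ is forward invariant, it contains no critical point of any iterate of $f$. It contains the finite singular values of all the iterates. We may therefore replace $f$ by an iterate, keeping the same set $P$, and assume that $f$ has an irrationally indifferent fixed point $z_0$.

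Let $\Delta$ be the Siegel disk around $z_0$ if there is one, and $\Delta\coloneqq\{z_0\}$ otherwise. The boundary of a Siegel disk is contained in $P$ \cite[Thm.~7]{Bergweiler}, so $\Delta$ is bounded. Thus $E\coloneqq P\cup\overline\Delta$ is a compact subset of $V$. By Lemma \ref{lemma-leave}, there are a Siegel compactum $K$ and a disk $B$ which meets $\partial K$ and is disjoint from $E$.

We apply Section \ref{sect-branches} with $K_0=L=K$. Take $x\in\partial\D$ at which $\psi$ has a radial limit $y\in B$, and arcs $I_n\ni x$ with $\|I_n\|=2\ell_n$. The points $w_n\coloneqq w_{I_n}$ lie at bounded hyperbolic distance from points of the radius to $x$ which tend to its end. So $w_n\to y$, by Lemma \ref{lemma-GH}(a) and \eqref{eq-lip}. By Lemma \ref{lemma-return},
\[G^{q_n}(w_n)\to y\qquad\text{and}\qquad|(G^{q_n})'(w_n)|\asymp1.\]
Since $B\cap P=\emptyset$, the germ of $G^{q_n}$ at $w_n$ extends univalently to $B$. By Koebe's theorem, a subsequence of these extensions converges to a univalent map fixing $y$. The corresponding iterates $f^{q_n}$ then converge near $y$ to the inverse of this map.

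Hence there are no repelling periodic points near $y$, so $y$ belongs to the Fatou set. Its component is periodic, because $f^{q_n}(y)\to y$ along the subsequence. As $y\in K$, Lemma \ref{lemma-fatou} shows that this component is $\Delta$. This contradicts $y\in B$.
\end{proof}

\end{document}
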